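\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Poincar\'e-Einstein fillings of unbounded topology]{Poincar\'e-Einstein fillings of unbounded topology with a fixed positive conformal infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\re}{{\rm Re}\,}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\begin{abstract}
In every dimension at least seven, we construct Poincar\'e-Einstein manifolds with arbitrarily large second Betti number which all have the same conformal infinity, of positive Yamabe type. Thus positive scalar curvature on the boundary does not make the number of bulk topologies finite.
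\end{abstract}

\maketitle

\section{Introduction}
A basic problem in conformal geometry and in the AdS/CFT correspondence is to describe all Einstein manifolds with a given boundary at infinity. Let $X$ be the interior of a compact $(n+1)$-manifold with boundary $M$ and boundary defining function $\varrho$. A metric $g$ on $X$ is Poincar\'e-Einstein if $\Ric(g)=-ng$ and $\varrho^2g$ extends to a $C^2$ metric on $\overline{X}$. The conformal class $[\gamma]$ induced on $M$ is the conformal infinity, and $(X,g)$ is called a filling of $(M,[\gamma])$. See \cite{GL,Biquard} for the perturbative existence theory.

The topology of a filling is not determined by its boundary \cite{HP}. Craig \cite{Craig}, using the Dehn filling method of Anderson, found conformal classes with fillings of infinitely many homotopy types. His examples degenerate by forming cusps.

The situation is much more rigid when $\gamma$ has positive scalar curvature. In that case Witten-Yau \cite{WY} showed that $M$ is connected and carries the fundamental group of $X$. Near the round sphere the filling is unique \cite{CGJQ}. Anderson \cite[\S 2--3]{Anderson} proposed positivity as the condition which should rule out infinite families of fillings. In dimension four he states a finiteness theorem under an upper bound on the Euler characteristic. He leaves open the possibility of fillings of a single class with $\chi\to+\infty$, and suggests that the theory should extend to higher dimensions in the presence of symmetry. Very recently, four-dimensional fillings with unbounded $b_2$ and uniformly positive Yamabe constant at infinity were constructed in \cite{UB}; there the conformal class is allowed to change with the filling.

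To our knowledge, it was not known in any dimension whether a \emph{fixed} class of positive type can have fillings of infinitely many topological types. Our theorem states that it can. Let $p\in\{2,3\}$, $q\geq1$, $d=p+3$ and $n=q+d$. Let $T=\R^q/\Z^q$ with its flat metric $g_T$, and let $L_N=S^3/\Z_N$ be the quotient by the $N$th roots of unity. Let $g_1,g_2$ be the round metrics on $S^p$, $S^3$ with Einstein constant $d-1$. Then
\[
M_N=T\times S^p\times L_N,\qquad \gamma=g_T+g_1+g_2
\]
has scalar curvature $d(d-1)>0$.

\begin{thm}\label{thm:main}
Fix $N$ sufficiently large. For every sufficiently large integer $k$, the conformal manifold $(M_N,[\gamma])$ has a Poincar\'e-Einstein filling $(X_k,g_k)$ with
\[
X_k=T^{q-1}\times W_k,\qquad b_2(W_k)=k .
\]
If $(p,q)=(3,1)$, then $\dim X_k=8$ and $\chi(X_k)=4k$.
\end{thm}

Taking $p=2$ gives every dimension $n+1\geq7$. Our method does not apply in dimensions $4$, $5$ and $6$.

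The proof is by gluing at three scales. We start from a singular filling with transverse cone $C(S^p\times L_N)$ along a torus. We resolve the cone by the Ricci-flat metric of B\"ohm \cite{Bohm1,Bohm2} at a scale $\epsilon$. This metric approaches its cone in an oscillatory way, so there is a sequence $\epsilon\to0$ for which the resolution does not change the conformal infinity. Relative to the scale $\epsilon$, the torus is now long, while the Hopf circles of $L_N$ are short. This leaves room to perform $k\sim\epsilon^{-1}$ surgeries on the Hopf circles, each modelled on the Riemannian Schwarzschild-Tangherlini metric.

Both ingredients have a history. The oscillation was exploited by B\"ohm \cite{Bohm1} on closed manifolds. Aharony-Urbach-Weiss \cite{AUW} observed that it gives infinitely many fillings of a product of two spheres, on two topological types; see also \cite{Delay} for symmetry breaking fillings related to B\"ohm's metrics. Periodic arrays of black holes go back to Myers \cite{Myers}, and many black holes inserted along a short circle were recently used to build closed Einstein four-manifolds with large $b_2$ \cite{Ozuch} (see also \cite{LiSun}). Here the point is that $N$ can be chosen independently of $\epsilon$, and hence of $k$.

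Section~\ref{sec:def} collects formulas for symmetric Einstein deformations. Section~\ref{sec:models} describes the three model geometries and the kernel of the linearized equation on each. The approximate solutions are built in Section~\ref{sec:approx} and corrected in Section~\ref{sec:fill}. Section~\ref{sec:phys} comments on the AdS/CFT correspondence.

\section{Einstein deformations with symmetry}\label{sec:def}
\subsection{Definitions}
Consider a metric $dt^2+\sum e^{2y_i(t)}\gamma_i$, where $\gamma_i$ has dimension $d_i$ and Einstein constant $\lambda_i$. Put $H=\sum d_i\dot y_i$. The Ricci tensor is diagonal, with radial and tangential eigenvalues
\begin{equation}\label{eq:ric}
-\sum d_i(\ddot y_i+\dot y_i^2),\qquad -\ddot y_i-H\dot y_i+\lambda_ie^{-2y_i}.
\end{equation}
If the tangential eigenvalues equal $-\Lambda$, then the radial one does so exactly when
\begin{equation}\label{eq:constraint}
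H^2-\sum d_i\dot y_i^2=\sum d_i\lambda_ie^{-2y_i}+\Lambda\Big(\sum d_i-1\Big).
\end{equation}
We will use the ansatz
\begin{equation}\label{eq:ansatz}
g[A,B,u]=dt^2+e^{2A}g_T+e^{2B}(e^{6u}g_1+e^{-2pu}g_2),
\end{equation}
for which $H=q\dot A+d\dot B$. Equality of the eigenvalues on the two spheres reads
\begin{equation}\label{eq:u}
\ddot u+H\dot u=\tfrac{d-1}{d}e^{-2B}(e^{-6u}-e^{2pu}).
\end{equation}
The choice $(A,B,u)=({\rm const},\log t,0)$ is Ricci-flat, and we call it the cone. We freely lift tensors from $T$ to $\R^q$ and from $L_N$ to $S^3$. Expansions of solutions of ODEs may be differentiated: by $t\partial_t$ if the error is a power of $t$, and by $\partial_t$ if it is exponential.

Write the unit metric on $S^3$ as $\eta^2+g_{FS}$, where $\eta$ is the Hopf connection form. Let $\theta_i$ be the coordinates on $T$. Let $G_k$ be the group generated by $O(p+1)$ acting on $S^p$, by $U(2)$ and complex conjugation acting on $L_N$, by the reflections $\theta_i\mapsto-\theta_i$, by all translations of $\theta_2,\dots,\theta_q$, and by $\theta_1\mapsto\theta_1+1/k$. A $G_k$-invariant symmetric 2-tensor is \emph{radial} if it is also independent of $\theta_1$. Such a tensor is a combination of $dt^2,d\theta_i^2,g_1,\eta^2,g_{FS}$ with coefficients depending on $t$.

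We regard symmetric 2-tensors as endomorphisms, so their norms do not change when the metric is rescaled. Let $K$ have eigenvalue $3$ on $S^p$ and $-p$ on $S^3$. Let $Q$ have eigenvalue $2$ on the Hopf direction and $-1$ on its complement in $S^3$. Both are zero in the other directions. A radial tensor splits orthogonally as
\begin{equation}\label{eq:split}
h=h^0+2\varphi K+vQ,
\end{equation}
where $h^0$ has a single eigenvalue on $S^p\times S^3$. The function $\varphi$ is the variation of $u$.

\subsection{Linearization}
Let $\mathcal{B}h=\delta h+\frac12d\,{\rm tr}\,h$ and
\[
Ph=\nabla^*\nabla h-2\mathring{R}h .
\]
With $E=\Ric(g)+\Lambda g$, the linearization of $g\mapsto\Ric(g)+\Lambda g$ is \cite[1.174]{Besse}
\begin{equation}\label{eq:lin}
h\mapsto\tfrac12Ph-\delta^*\mathcal{B}h+\tfrac12(E\circ h+h\circ E).
\end{equation}

Suppose that \eqref{eq:ansatz} is Einstein. The tensor $vQ$ is trace-free and divergence-free, so $P(vQ)$ is found by linearizing the Ricci tensor. On the Berger sphere $c^2\eta^2+b^2g_{FS}$, the two Ricci eigenvalues differ by $4(c^2-b^2)/b^4$. Hence
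\begin{equation}\label{eq:PQ}
P(vQ)=(-\ddot v-H\dot v+8b^{-2}v)Q,
\end{equation}
where $b(t)$ is the radius of $S^3$. If $u\equiv0$, the same reasoning and \eqref{eq:u} give
\begin{equation}\label{eq:PK}
P(\varphi K)=-\big(\ddot\varphi+H\dot\varphi+2(d-1)e^{-2B}\varphi\big)K.
\end{equation}
As $P$ is formally self-adjoint, $v$ always decouples, and when $u\equiv0$ all three terms of \eqref{eq:split} decouple. In that case the equation for $h^0$ involves $g_1+g_2$ only through its dimension and Einstein constant, so we may study it with $S^p\times S^3$ replaced by the unit sphere $S^d$.

On the cone, the indicial equation of \eqref{eq:PK} is $\zeta^2+(d-1)\zeta+2(d-1)=0$. Since $d<9$, its roots are not real. We denote them by $\zeta,\bar\zeta$, where
\[
\zeta=-\nu+i\beta,\qquad \nu=\tfrac{d-1}{2}\geq2,\qquad\beta>0 .
\]
Of the indicial roots of \eqref{eq:PQ} on the cone, one is positive and the other is less than $1-d$.

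\begin{lem}\label{lem:TT}
Let $g$ be complete and noncompact, with bounded curvature and $\Ric=-\Lambda g$, $\Lambda\geq0$. If $Ph=0$ and $h\to0$ at infinity, then $h$ is trace-free, divergence-free, and solves the linearized Einstein equation.
\end{lem}
\begin{proof}
We have $(\nabla^*\nabla+2\Lambda){\rm tr}\,h=0$ and $(\nabla^*\nabla+\Lambda)\delta h=0$. Also $\nabla h\to0$ by interior estimates. Apply the maximum principle and \eqref{eq:lin}.
\end{proof}

\begin{lem}\label{lem:ode}
Let $g=ds^2+e^{2y_0}g_{S^j}+\sum_{i\geq1}e^{2y_i}\gamma_i$ be a smooth Einstein metric on $\R^{j+1}\times\prod F_i$, where $j\geq1$ and $s$ is the distance to the origin of $\R^{j+1}$. Let $h$ be a smooth solution of the linearized Einstein equation which is a combination of $ds^2,g_{S^j},\gamma_i$ with coefficients depending on $s$. If the components of $h$ along the $F_i$ vanish at $s=0$, then $h=L_{\xi\partial_s}g$ for a smooth odd function $\xi(s)$.
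\end{lem}
\begin{proof}
Solve $2\xi'=h(\partial_s,\partial_s)$, $\xi(0)=0$. Then $h-L_{\xi\partial_s}g$ is a smooth tensor given by variations $z_i$ of the $y_i$, and all $z_i(0)=0$. (For $i=0$ this follows from continuity at the origin.) Linearizing \eqref{eq:ric} gives
\[
z_i''+Hz_i'+y_i'\sum_ld_lz_l'+2\lambda_ie^{-2y_i}z_i=0\quad(i\geq1),\qquad\sum_ld_l(z_l''+2y_l'z_l')=0 .
\]
Here $H=j/s+O(s)$, $y_0'=1/s+O(s)$, and $y_i'=O(s)$ for $i\geq1$. Suppose $z_i=\alpha_is^m+O(s^{m+1})$ for all $i$, with $m\geq1$. The first equations give $m(m+j-1)\alpha_i=0$ for $i\geq1$, and then the last gives $jm(m+1)\alpha_0=0$. So $\mathbf{z}=(z_i,sz_i')$ vanishes to infinite order. The same equations give $|s\mathbf{z}'|\leq C|\mathbf{z}|$ on bounded intervals, hence $\mathbf{z}\equiv0$.
\end{proof}

\section{Model geometries}\label{sec:models}
\subsection{The singular filling}
\begin{lem}\label{lem:outer}
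There is a smooth metric $dt^2+e^{2A_0}g_T+e^{2B_0}g_{S^d}$ on $T\times\R^{d+1}$ with $\Ric=-ng$ and $H\geq n$, such that as $t\to\infty$
\[
A_0=t+c_0+a_2e^{-2t}+O(e^{-4t}),\qquad B_0=t+c_0+b_2e^{-2t}+O(e^{-4t})
\]
for constants $c_0,a_2,b_2$.
\end{lem}
\begin{proof}
Put $R=e^B$, $x=R\dot A$, $y=R\dot B$, and let a prime denote $R\partial_t$. The tangential equations become $R'=Ry$ and
\[
x'=-x(qx+(d-1)y)+nR^2,\qquad y'=-y(qx+(d-1)y)+d-1+nR^2 .
\]
At the fixed point $(R,x,y)=(0,0,1)$ the eigenvalues are $1$, $1-d$, $2-2d$. The unstable curve is analytic and is preserved by $R\mapsto-R$. Along it, $x$ and $y-1$ are therefore even analytic functions of $R$ vanishing at $0$, and we obtain a smooth metric near $T\times\{0\}$. The difference $\mathcal{C}$ of the two sides of \eqref{eq:constraint} is bounded near $t=0$ and satisfies $\dot{\mathcal{C}}=-2H\mathcal{C}$. Hence $\mathcal{C}=0$.

With $J=e^{qA+dB}$, the tangential equations show that $J\dot A$ and $J(\dot B-\dot A)$ increase from $0$, so $0<\dot A<\dot B$. The radial equation gives $\dot H\leq n-H^2/n$, so $H\leq n\coth t$ and the solution exists for all $t$. By \eqref{eq:constraint} and Cauchy-Schwarz, $H\geq n$, and so $\dot B\geq1$. Thus $H-n$ and $e^{-2B}$ are $O(e^{-2t})$, and by the tangential equations so is $\mathbf{v}=(\dot A-1,\dot B-1)$. These equations now take the form $\dot{\mathbf{v}}+\mathbf{M}\mathbf{v}=\mathbf{c}\,e^{-2t}+O(e^{-4t})$, with $\mathbf{c}$ constant and $\mathbf{M}$ a constant matrix with eigenvalues $n,2n>4$. This gives the expansions, after adding a constant to $A$.
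\end{proof}

It follows that $g_0=g[A_0,B_0,0]$ is Einstein on $(0,\infty)\times M_N$, and has a $C^2$ compactification at $t=\infty$ with $\varrho=e^{-t}$ and conformal infinity $[\gamma]$. As $t\to0$,
\[
A_0=\log a+O(t^2),\qquad B_0=\log t+O(t^2)
\]
for a constant $a>0$.

On $g_0$, the equation $P(\psi K)=0$ converges exponentially to $\ddot\psi+n\dot\psi=0$ at infinity. Its solutions tending to zero thus form a line. Let $\psi$ span this line. Then $\psi=O(e^{-nt})$ at infinity, and by the Frobenius method
\begin{equation}\label{eq:psi}
\psi=\re(c_1t^\zeta)+O(t^{2-\nu})\quad\text{as }t\to0,\qquad c_1\in\mathbb{C}^* .
\end{equation}

\begin{lem}\label{lem:kerouter}
Let $h$ be radial with $Ph=0$.

{\rm (a)} On the cone, if $|h|\leq Ct^{-\nu}$, then $h=2\,\re(Zt^\zeta)K$ for some $Z\in\mathbb{C}$.

{\rm (b)} On $g_0$, if $|h|\leq Ct^{-\nu}$ near $0$ and $h\to0$ at infinity, then $h=2\kappa\psi K$ for some $\kappa\in\R$.
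\end{lem}
\begin{proof}
The component $\varphi$ has the stated form by \eqref{eq:PK}. The indicial roots of \eqref{eq:PQ} force $v\to0$ as $t\to0$, so $v=0$ by the maximum principle. View $h^0$ as a tensor on $T\times(\R^{d+1}\setminus0)$. Since $\nu<d-1$, its singularity is removable. In case (a) its components are harmonic functions tending to zero, so $h^0=0$.

In case (b), apply Lemma \ref{lem:TT}. The tensors $e^{2A_0}d\theta_i^2$ solve the linearized equation, so Lemma \ref{lem:ode} gives
\[
h^0=\sum\alpha_ie^{2A_0}d\theta_i^2+L_{\xi\partial_t}g
\]
with constants $\alpha_i$. The eigenvalues $2\xi\dot B_0$ and $\alpha_i+2\xi\dot A_0$ tend to zero, hence $\xi\to0$ and $\alpha_i=0$. Now ${\rm tr}\,h^0=0$ says that $\xi e^{qA_0+dB_0}$ is constant, so $\xi=0$.
\end{proof}

\subsection{The B\"ohm metric}
B\"ohm \cite{Bohm1,Bohm2} proved that $\Y=\R^{p+1}\times S^3$ carries a complete smooth Ricci-flat metric
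\[
g_\Y=dt^2+e^{2B_1}(e^{6u_1}g_1+e^{-2pu_1}g_2).
\]
We derive the asymptotics in the form needed below.

\begin{lem}\label{lem:bohm}
After translating $t$ and rescaling, the core $\{0\}\times S^3$ is $\{t=1\}$, and as $t\to\infty$
\[
B_1=\log t+O(t^{-2\nu}),\qquad u_1=\re(ct^\zeta)+O(t^{-2\nu}),\qquad c\in\mathbb{C}^* .
\]
\end{lem}
\begin{proof}
Drop the subscripts and use the variable $s$ with $ds=e^{-B}dt$. Let $\Pi(u)=(d-1)(pe^{-6u}+3e^{2pu})$, a proper strictly convex function with minimum $\Pi(0)=d(d-1)$. Equations \eqref{eq:constraint} and \eqref{eq:u} become
\[
d(d-1)B'^2=3pd\,u'^2+\Pi(u),\qquad u''+(d-1)B'u'=-\frac{\Pi_u}{6pd}.
\]
So $B'\geq1$, and the energy $3pd\,u'^2+\Pi$ has derivative $-6pd(d-1)B'u'^2$. Therefore $(u,u')\to0$. The origin is a focus of this planar system with eigenvalues $\zeta,\bar\zeta$, and $u\not\equiv0$. Thus $u=\re(ce^{\zeta s})+O(e^{-2\nu s})$ with $c\neq0$. After translating $s$ and $t$, we get $B=s+O(e^{-2\nu s})$ and $t=e^s(1+O(e^{-2\nu s}))$. Finally $e^B-t$ increases to $0$, so $t$ is positive at the core, and we rescale to make it $1$.
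\end{proof}

Let $\xi_*$ vanish at $t=1$ and solve ${\rm div}(\xi_*\partial_t)=d+1$ on $\Y$. Then $\xi_*=t+O(t^{1-2\nu})$. The trace-free tensor $h_*=L_{\xi_*\partial_t}g_\Y-2g_\Y$ has $\varphi$-component
\begin{equation}\label{eq:phistar}
\varphi_*=\xi_*\dot u_1=\re(c\,\zeta\,t^\zeta)+O(t^{-2\nu}).
\end{equation}
Fix $\ell_0\in(0,1]$ such that $(2\pi/\ell_0)^2$ exceeds twice the supremum of the operator norm of $\mathring{R}$ on $\R^q\times\Y$.

\begin{lem}\label{lem:kerbohm}
Let $Ph=0$ on $\R^q\times\Y$, with $h\to0$ as $t\to\infty$. Suppose $h$ is periodic in the first Euclidean coordinate with period $\ell\leq\ell_0$, and is invariant under the other generators of $G_k$. Then $h=\kappa h_*$ for some $\kappa\in\R$.
\end{lem}
\begin{proof}
The $m$th Fourier coefficient of $h$ satisfies $Ph_m+(2\pi m/\ell)^2h_m=0$. For $m\neq0$ the function $|h_m|^2$ is subharmonic and decays, so it vanishes. Hence $h$ is radial, and $v=0$ by \eqref{eq:PQ} and the maximum principle. The tensors $g_\Y$ and $d\theta_i^2$ solve the linearized equation. By Lemmas \ref{lem:TT} and \ref{lem:ode},
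\[
h=-2\kappa g_\Y+\sum\alpha_id\theta_i^2+L_{\xi\partial_t}g_\Y .
\]
Decay gives $\alpha_i=0$, and ${\rm tr}\,h=0$ gives $\xi=\kappa\xi_*$.
\end{proof}

\subsection{The Schwarzschild-Tangherlini metric}
For $\mu>0$, the metric
\[
g_\cS=Vd\tau^2+V^{-1}d\rho^2+\rho^2g_{S^{p+1}},\qquad V=1-(\mu/\rho)^p,\qquad\rho\geq\mu,
\]
is smooth and Ricci-flat on $\cS=\R^2\times S^{p+1}$ when $\tau$ has period $4\pi\mu/p$. The next lemma is a form of the known rigidity of this metric under static perturbations \cite{RW,IK}. We include a proof adapted to our gauge.

\begin{lem}\label{lem:kerS}
Let $Ph=0$ on $\cS$ with $|h|\leq C\rho^{-3/2}$. If $h$ is invariant under $O(2)$ acting on $\R^2$ and under $O(1)\times O(p+1)$ acting on $S^{p+1}$, then $h=0$.
\end{lem}
\begin{proof}
Take $\mu=1$. Interior estimates give $\nabla^jh=O(\rho^{-3/2-j})$, and Lemma \ref{lem:TT} applies. The isotypic projections for $O(p+2)$ preserve the hypotheses. We may therefore assume that $h$ is built from one zonal harmonic $\Theta$ of degree $l$, with eigenvalue $\lambda=l(l+p)$. Invariance under the antipodal map makes $l$ even. Let $s$ be the distance to $\{\rho=1\}$, write a prime for $\partial_s$, and put $x=V'/2V>0$ and $y=\rho'/\rho$.

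\smallskip
$\bullet$ Suppose $l=0$. Lemma \ref{lem:ode} gives $h=\kappa g_\cS+L_{\xi\partial_s}g_\cS$, with $\xi=O(s)$. The eigenvalue $\kappa+2\xi x$ on the circle tends to zero, and $x=O(s^{-p-1})$. So $\kappa=0$, and then ${\rm tr}\,h=0$ gives $\xi=0$.

\smallskip
$\bullet$ Suppose $l\geq2$. Write
\[
h=\Theta\,h_1+(h_2\otimes d\Theta+d\Theta\otimes h_2)+h_3\Theta\,g_{S^{p+1}}+h_4(\nabla^2\Theta)_0,
\]
where the $h_i$ are smooth $O(2)$-invariant tensors on $\R^2$, and derivatives of $\Theta$ are taken on the unit sphere. Let $f=h_4/2\rho^2$ and $\Xi=\Theta\,(h_2-\rho^2df)^\sharp+f\nabla\Theta$. This vector field is smooth and $O(\rho^{-1/2})$, and
\[
h-L_\Xi g_\cS=2\Theta\,(f_1Vd\tau^2+f_2ds^2+f_3\rho^2g_{S^{p+1}})
\]
with bounded functions $f_i(s)=O(\rho^{-3/2})$.

The trace-free part of the linearized equation along the sphere is $f_1+f_2+(p-1)f_3=0$. Put $\phi=f_1+pf_3=f_3-f_2$. The level sets of $s$ have principal curvatures $x,y$, with variations $(f_1'-xf_2)\Theta$ and $(f_3'-yf_2)\Theta$. Their scalar curvature is $p(p+1)\rho^{-2}$, with variation $2\rho^{-2}(\lambda\phi-p(p+1)f_3)\Theta$. The linearized contracted Codazzi and Gauss equations are therefore
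\begin{align}
\phi'+(2x+(p-1)y)\phi&=(p+1)xf_3,\label{eq:codazzi}\\
(p+1)(y\phi'+xf_3')&=(\lambda-p(p+1))\rho^{-2}\phi.\notag
\end{align}
We eliminate $f_3$, using $x'=-Hx$ and $y'=-Hy+p\rho^{-2}$ with $H=x+(p+1)y$. The result is
\[
\phi''+(3x+(3p+1)y)\phi'=(\lambda-2p^2)\rho^{-2}\phi .
\]
In terms of $z=\rho^p$, $F=z(z-1)\phi$ and $m=l/p$, this is
\[
z(z-1)F_{zz}=m(m+1)F,\qquad F(1)=0 .
\]
In particular $F^2$ is convex. If $F\not\equiv0$, we may thus assume $F,F_z>0$ for large $z$. There $F_{zz}\geq m(m+1)z^{-2}F$, so the positive function $z^{-2m}(z^mF)_z$ is nondecreasing. Integrating gives $F\geq C^{-1}z^{m+1}$, that is,
\[
\phi\geq C^{-1}\rho^{l-p}\geq C^{-1}\rho^{-1}.
\]
This contradicts the decay. So $\phi=0$, and all $f_i$ vanish by \eqref{eq:codazzi}. Now $h=L_\Xi g_\cS$ and $\mathcal{B}h=0$ imply $\nabla^*\nabla\Xi=0$. Since $\Xi$ decays, it is zero.
\end{proof}

\section{Approximate solutions}\label{sec:approx}
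From now on, constants $C$ are independent of $N$ and $k$.

\subsection{Global setup}
Normalize $\psi$ so that $|c_1|=|c|$. The numbers $\epsilon>0$ with
\begin{equation}\label{eq:phase}
c\,\epsilon^{-i\beta}=c_1
\end{equation}
form a geometric progression of ratio $e^{2\pi/\beta}$. Given $k$, let $\epsilon$ be the solution for which
\[
\ell:=\frac{a}{k\epsilon}\in(e^{-2\pi/\beta}\ell_0,\ell_0].
\]
Thus $\epsilon$ is comparable to $1/k$. Define three triples of functions of $t$:
\begin{align*}
U_{out}&=(A_0,\ B_0,\ \epsilon^\nu\psi),\\
U_{neck}&=(\log a,\ \log t,\ \epsilon^\nu\re(c_1t^\zeta)),\\
U_{in}&=(\log a,\ \log\epsilon+B_1(t/\epsilon),\ u_1(t/\epsilon)).
\end{align*}
By \eqref{eq:psi}, Lemma \ref{lem:bohm} and \eqref{eq:phase}, on $2\epsilon\leq t\leq2$ we have
\begin{equation}\label{eq:match}
U_{in}-U_{neck}=O((\epsilon/t)^{2\nu}),\qquad U_{out}-U_{neck}=O(t^2).
\end{equation}
Let $\chi_0$ be a cutoff function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $t>\epsilon$ set
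\[
U=U_{neck}+\chi_0(t)(U_{in}-U_{neck})+\big(1-\chi_0(t/\epsilon-1)\big)(U_{out}-U_{neck}).
\]
Then $U=U_{out}$ for $t\geq2$ and $U=U_{in}$ for $t\leq2\epsilon$. So $g[U]$ extends to a smooth metric on $T\times\R^{p+1}\times L_N$, equal to $a^2g_T+\epsilon^2g_\Y$ near the core.

\subsection{Local surgery}
Put $x=(a\theta_1/\epsilon,\ (t/\epsilon-1)\omega)$, where $\omega\in S^p$. This takes values in $(\R/k\ell\Z)\times\R^{p+1}$. Let $\rho$ be the Euclidean distance from $x$ to the nearest of the $k$ points $(j\ell,0)$. Let $b_0$ be the radius of the core sphere of $g_\Y$, and let $g'$ be the flat metric $\epsilon^{-2}a^2\sum_{i\geq2}d\theta_i^2$. Near each of the $k$ points,
\begin{equation}\label{eq:before}
\epsilon^{-2}g[U]=g'+d\rho^2+\rho^2g_{S^{p+1}}+b_0^2(\eta^2+g_{FS})+O(\rho^2).
\end{equation}
Set $\mu=pb_0/2N$, and assume $4\sqrt\mu<\ell$. Define $X_k$ by deleting $\{\rho<\mu\}$ and collapsing the Hopf circles in $\{\rho=\mu\}$. The form $b_0\eta$ has period $2\pi b_0/N=4\pi\mu/p$ on these circles. Hence
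\begin{equation}\label{eq:after}
g'+V^{-1}d\rho^2+\rho^2g_{S^{p+1}}+b_0^2(V\eta^2+g_{FS})
\end{equation}
is smooth on $X_k$ near $\{\rho=\mu\}$. Apart from the flat factor, it is a bundle over $S^2$ with fibre $(\cS,g_\cS)$. We define $g$ on $X_k$ by letting $\epsilon^{-2}g$ interpolate, with the cutoff $\chi_0(\rho/\sqrt\mu)$, between \eqref{eq:after} on $\{\rho\leq\sqrt\mu\}$ and $\epsilon^{-2}g[U]$ on $\{\rho\geq2\sqrt\mu\}$. The group $G_k$ acts isometrically on $(X_k,g)$.

We can now compute the topology. Let $\Omega$ be the complement of $k$ balls in $S^1\times\R^{p+1}$, and let $D_N$ be the disc bundle over $S^2$ with boundary $L_N$. Then $X_k=T^{q-1}\times W_k$, where $W_k$ is the union of $\Omega\times L_N$ and $k$ copies of $S^{p+1}\times D_N$, glued along copies of $S^{p+1}\times L_N$. With rational coefficients, $H_2(\Omega\times L_N)=0$, and $H_1$ and $H_2$ of $S^{p+1}\times L_N$ vanish. The Mayer-Vietoris sequence gives
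\begin{equation}\label{eq:top}
b_2(W_k)=k,\qquad\chi(W_k)=2k\,\chi(S^{p+1}).
\end{equation}

\subsection{Estimate of the Ricci tensor}
Define the weight functions
\[
r=\min\{\epsilon\rho,1\},\quad w=e^{-3t}\min\{(\epsilon/r)^{3/2},(\epsilon/r)^\nu\},\quad\sigma=\min\{1,r+\epsilon/r\}.
\]
On the neck $2\epsilon\leq t\leq1$, these are comparable to $t$, $(\epsilon/t)^\nu$ and $t+\epsilon/t$. Everywhere,
\begin{equation}\label{eq:wmax}
w\leq w/\sigma\leq\mu^{-3/2}.
\end{equation}
By construction $|\nabla^j{\rm Rm}|\leq C_jr^{-2-j}$. So the pullback of $r(z)^{-2}g$ by the exponential map at $z\in X_k$ has uniformly bounded geometry on a ball $\mathbb{B}_z\subset T_zX_k$ of fixed small radius, on which the weights vary by a bounded factor. Fix $\alpha\in(0,1)$. For $G_k$-invariant symmetric 2-tensors, set
\[
\|h\|=\sup_z\frac{|h|_{C^{2,\alpha}(\mathbb{B}_z)}}{w(z)},\qquad\|f\|'=\sup_z\frac{r(z)^2|f|_{C^{0,\alpha}(\mathbb{B}_z)}}{\sigma(z)w(z)} .
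\]
Denote the resulting Banach spaces by $\mathcal{H}$ and $\mathcal{H}'$.

\begin{lem}\label{lem:error}
The tensor $E=\Ric(g)+ng$ satisfies $\|E\|'\leq C(\mu^{7/4}+\epsilon^{1/2})$.
\end{lem}
\begin{proof}
Each bound below also holds for scale-invariant derivatives.

\smallskip
$\bullet$ Suppose $\rho\leq2\sqrt\mu$. Since $g_\cS$ is Ricci-flat, the only nonzero Ricci eigenvalues of \eqref{eq:after} are those of the Berger spheres, namely $2V/b_0^2$ and $(4-2V)/b_0^2$. These are bounded. In the interpolation region, \eqref{eq:before} and \eqref{eq:after} differ by $O(\mu)$. So $r^2|E|\leq C\mu$, while $\sigma w\geq C^{-1}\mu^{-3/4}$.

\smallskip
$\bullet$ On the rest of $\{t\leq3\epsilon\}$, \eqref{eq:match} gives $r^2|E|\leq C\epsilon^2$, while $\sigma w\geq C^{-1}$.

\smallskip
$\bullet$ Suppose $t\geq3\epsilon$. Since $\psi K$ solves the linearized equation on $g_0$, the error of $g[U_{out}]$ is quadratic in $\epsilon^\nu\psi$. Together with \eqref{eq:match}, this gives
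\begin{equation}\label{eq:err1}
r^2|E|\leq Cw^2 .
\end{equation}
This suffices for $t\geq1$. For $t\leq1$ we need a second bound. By \eqref{eq:ric}, the eigenvalues of $t^2\Ric$ are a smooth function $\mathcal{R}(\mathbf{u})$ of the 2-jet in $\log t$ of $\mathbf{u}=U-(\log a,\log t,0)$, and $\mathcal{R}(0)=0$. We have $\mathbf{u}=\mathbf{u}_0+\mathbf{u}_1+O(t^2w)$, where $\mathbf{u}_0=O(t^2)$ corresponds to $g_0$ and $\mathbf{u}_1=O(w)$ to $g[U_{in}]$. Therefore
\[
\mathcal{R}(\mathbf{u})=\mathcal{R}(\mathbf{u}_0)+\mathcal{R}(\mathbf{u}_1)+O(t^2w)=-nt^2+O(t^2w).
\]
Combining this with \eqref{eq:err1} and $\nu\geq2$, we find
\[
r^2|E|\leq Cw\min\{t^2,\epsilon^2/t^2\}\leq C\epsilon w\leq C\epsilon^{1/2}\sigma w.\qedhere
\]
\end{proof}

\section{Einstein fillings}\label{sec:fill}
\subsection{Inverting $P$}
We argue by contradiction and rescaling, as in \cite[\S 4.3]{CGPY}. There the weight lies in a gap between indicial roots, and the limiting equations have only the zero solution. Here the weight $t^{-\nu}$ is critical, and three of the limiting equations have kernels. The factor $\sigma$ allows us to compare these kernels across the neck.

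\begin{lem}\label{lem:invert}
For all sufficiently large $N$ and $k$, the operator $P:\mathcal{H}\to\mathcal{H}'$ is invertible, and $\|h\|\leq C\|Ph\|'$.
\end{lem}
\begin{proof}
We begin near infinity. There the sectional curvatures tend to $-1$ uniformly, so there is a fixed $t_1\geq2$ such that $2\langle\mathring{R}h,h\rangle\leq3|h|^2$ on $\{t\geq t_1\}$. By Kato's inequality, $(-\Delta-3)|h|\leq|Ph|$ on this set. Since $H\geq n\geq6$, we also have $(-\Delta-3)e^{-jt}\geq e^{-jt}$ for $j=2,3$. The maximum principle, applied to $e^{2t}(|h|-{\rm const}\cdot e^{-3t})$, gives for $h\in\mathcal{H}$
\begin{equation}\label{eq:barrier}
\sup_{t\geq t_1}e^{3t}|h|\leq\sup_{t=t_1}e^{3t}|h|+\sup_{t\geq t_1}e^{3t}|Ph| .
\end{equation}
For fixed $N,k$, add to $P$ a sufficiently large invariant function with compact support. The two barriers then extend to global ones, and solving Dirichlet problems on an exhaustion shows that the new operator is invertible (cf.\ \cite{GL}). So $P$ is Fredholm of index zero, and it remains to prove the estimate.

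Schauder theory gives $\|h\|\leq C(\sup|h|/w+\|Ph\|')$. If the estimate fails, there are thus $N_i,k_i\to\infty$ and invariant tensors $h_i$ with
\[
\sup|h_i|/w=1,\qquad\|h_i\|\leq C,\qquad\|Ph_i\|'\to0 .
\]
By \eqref{eq:barrier} there are points $z_i$ with $t(z_i)\leq t_1$ and $|h_i(z_i)|\geq w(z_i)/2$. We pass to subsequences without comment. All limits below are taken in $C^2_{loc}$, on local covers, and satisfy $Ph=0$. At scales much larger than $\epsilon_i$ they are radial, because $h_i$ has period $1/k_i\leq C\epsilon_i$ in $\theta_1$.

By Lemma \ref{lem:kerouter}(b),
\begin{equation}\label{eq:limout}
\epsilon_i^{-\nu}h_i\to2\kappa_0\psi K\quad\text{on }g_0,\qquad\kappa_0\in\R.
\end{equation}
The metrics $\epsilon_i^{-2}g$ converge to $\R^q\times\Y$ away from the set $\{\rho=0\}$, which has codimension $p+2\geq4$. The limit of $h_i$ is $O(\rho^{-3/2})$ near this set, so its singularity is removable. By Lemma \ref{lem:kerbohm},
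\begin{equation}\label{eq:limin}
h_i\to\kappa_1h_*\quad\text{on }(\R^q\times\Y)\setminus\{\rho=0\},\qquad\kappa_1\in\R.
\end{equation}

We claim that $\kappa_0=\kappa_1=0$. On the neck $2\epsilon_i\leq t\leq1$, the metric $g$ is independent of $\theta_1$ and differs from the cone by $O(\sigma)$. Let $\varphi_i$ be the $\varphi$-component of the average of $h_i$ over $\theta_1$. By \eqref{eq:PK} and the bounds on $\|h_i\|$ and $\|Ph_i\|'$,
\[
\big|t^2\ddot\varphi_i+d\,t\dot\varphi_i+2(d-1)\varphi_i\big|\leq C(t+\epsilon_i/t)(\epsilon_i/t)^\nu .
\]
Put $D=t\partial_t$, $f_i=(t/\epsilon_i)^\nu\varphi_i$ and
\[
Z_i=t^{-\sqrt{-1}\beta}\big(f_i-\sqrt{-1}\,\beta^{-1}Df_i\big).
\]
Then $\beta|DZ_i|=|D^2f_i+\beta^2f_i|\leq C(t+\epsilon_i/t)$. Integrating,
\begin{equation}\label{eq:Z}
|Z_i(t'')-Z_i(t')|\leq C(t''+\epsilon_i/t'),\qquad2\epsilon_i\leq t'\leq t''\leq1 .
\end{equation}
Fix $R$ large. From \eqref{eq:psi} and \eqref{eq:limout} at one end, and from \eqref{eq:phistar}, \eqref{eq:phase} and \eqref{eq:limin} at the other, we obtain
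\[
\lim_iZ_i(1/R)=\kappa_0c_1+O(R^{-2}),\qquad\lim_iZ_i(\epsilon_iR)=\kappa_1\zeta c_1+O(R^{-\nu}).
\]
Letting $R\to\infty$ in \eqref{eq:Z} gives $\kappa_0=\kappa_1\zeta$. As $\zeta$ is not real, the claim follows. By \eqref{eq:Z} again,
\begin{equation}\label{eq:Zzero}
Z_i(s_i)\to0\quad\text{whenever }s_i\to0\text{ and }s_i/\epsilon_i\to\infty .
\end{equation}

Now let $r_i=r(z_i)$ and $\rho_i=\rho(z_i)$. We rescale the metric by $r_i^{-2}$, divide $h_i$ by $w(z_i)$, and take a limit based at $z_i$. This produces a nonzero solution $h_\infty$.

\smallskip
$\bullet$ If $r_i$ is bounded below, or if $\rho_i$ converges in $(0,\infty)$, then $h_\infty$ is a multiple of the limit in \eqref{eq:limout} or \eqref{eq:limin}. Both are zero.

\smallskip
$\bullet$ If $r_i\to0$ and $\rho_i\to\infty$, the limit space is the cone and $|h_\infty|\leq Ct^{-\nu}$. So $h_\infty=0$ by Lemma \ref{lem:kerouter}(a) and \eqref{eq:Zzero}.

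\smallskip
$\bullet$ If $\rho_i\to0$ and $\rho_i/\mu_i\to\infty$, we unwrap the Hopf circles and obtain the flat space $(\R^{p+2}\setminus0)\times\R^{q+2}$. The symmetries converge to include all translations of the second factor. The components of $h_\infty$ are then harmonic functions on $\R^{p+2}\setminus0$ bounded by $C\rho^{-3/2}$, and they vanish since $3/2<p$.

\smallskip
$\bullet$ If $\rho_i/\mu_i$ is bounded, then by \eqref{eq:after} the limit space is $\cS\times\R^2\times\R^{q-1}$, where $\R^2$ is the tangent plane to the base $S^2$. The tensor $h_\infty$ is invariant under translations and under $-1$ in the Euclidean factors, so it has no mixed components. Its Euclidean components are decaying harmonic functions on $\cS$, hence zero. Its component along $\cS$ vanishes by Lemma \ref{lem:kerS}; the required $O(2)$ symmetry comes from the Hopf action and complex conjugation.

\smallskip
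Every case gives a contradiction.
\end{proof}

\subsection{Contraction mapping}
We first solve the equation in the Bianchi gauge of \cite{Biquard}:
\begin{equation}\label{eq:gauged}
\Ric(g+h)+n(g+h)+\delta^*_{g+h}\mathcal{B}_gh=0 .
\end{equation}
By \eqref{eq:lin}, the left side is $E+\frac12Ph+\mathcal{Q}(h)$. Here $\mathcal{Q}(h)$ consists of $\frac12(E\circ h+h\circ E)$ and terms of the form $h*\nabla^2h$, $\nabla h*\nabla h$ and ${\rm Rm}*h*h$, with coefficients depending smoothly on $h$. Let $\mathcal{U}\subset\mathcal{H}$ be the closed ball of radius $\mu^{5/3}$. By \eqref{eq:wmax}, its elements satisfy $|h|\leq C\mu^{1/6}$, and
\[
\|\mathcal{Q}(h)-\mathcal{Q}(\tilde h)\|'\leq C\mu^{-3/2}\big(\|E\|'+\|h\|+\|\tilde h\|\big)\|h-\tilde h\|,\qquad h,\tilde h\in\mathcal{U}.
\]
Suppose $\epsilon\leq\mu^{7/2}$, and let $\mathcal{N}(h)=-2P^{-1}(E+\mathcal{Q}(h))$. Lemmas \ref{lem:error} and \ref{lem:invert} give
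\[
\|\mathcal{N}(0)\|\leq C\mu^{7/4},\qquad\|\mathcal{N}(h)-\mathcal{N}(\tilde h)\|\leq C\mu^{1/6}\|h-\tilde h\| .
\]
We now fix $N$ so large that $C\mu^{7/4}\leq\frac12\mu^{5/3}$ and $C\mu^{1/6}\leq\frac12$. This choice does not depend on $k$. For all large $k$ we have $\epsilon\leq\mu^{7/2}$, so $\mathcal{N}$ is a contraction of $\mathcal{U}$. Its fixed point $h$ solves \eqref{eq:gauged}, and $g_k=g+h$ is a smooth metric by elliptic regularity.

Near infinity, $g_k-g_0$ and its first two covariant derivatives are $O(e^{-3t})$. Hence $e^{-2t}g_k$ extends to a $C^2$ metric on $\overline{X}_k$, and the conformal infinity is $[\gamma]$.

It remains to show that $g_k$ is Einstein. All operators now refer to $g_k$. Let $\Xi$ be the vector field dual to $\mathcal{B}_gh$, and put $E_k=\Ric(g_k)+ng_k$ and $S={\rm tr}\,E_k$. Equation \eqref{eq:gauged} is the soliton equation $E_k+\frac12L_\Xi g_k=0$. Taking its trace, applying the Bianchi identity, and computing the variation of scalar curvature along $L_\Xi g_k=-2E_k$, we obtain
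\[
S=-{\rm div}\,\Xi,\qquad\Delta\Xi+\Ric(\Xi)=0,\qquad\Delta S-\Xi(S)=2nS-2|E_k|^2 .
\]
Since $S\to0$ at infinity, the last equation and the maximum principle give $S\geq0$. For large $t$ we have $\Delta|\Xi|\geq(n-1)|\Xi|$, while
\[
\Delta e^{-(n+1/2)t}=\big(\tfrac n2+\tfrac14+o(1)\big)e^{-(n+1/2)t}\leq(n-1)e^{-(n+1/2)t}.
\]
As $\Xi\to0$, comparison gives $\Xi=O(e^{-(n+1/2)t})$. The level sets of $t$ have volume $O(e^{nt})$, so $\int S=0$ by the divergence theorem. Therefore $S=0$, and the last equation gives $E_k=0$. Together with \eqref{eq:top}, this proves Theorem \ref{thm:main}.\qed

\section{Relation to the AdS/CFT correspondence}\label{sec:phys}
In Witten's formulation \cite{Witten}, the partition function of a conformal field theory on $(M,[\gamma])$ is approximated by $\sum e^{-I(g)}$, where the sum runs over all fillings and $I$ is the renormalized Einstein-Hilbert action. By Theorem \ref{thm:main}, this sum can involve infinitely many topologies even if $\gamma$ is homogeneous with positive scalar curvature. The fillings are also hard to tell apart from the boundary, since the proof gives
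\[
|g_k-g_0|\leq Ck^{-\nu}e^{-3t}\qquad\text{on }\{t\geq1\}.
\]
We have not studied their stability. We expect them to have negative modes, and we make no claim about their weight in the partition function.

\end{document}
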